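# Random codes in matrix models: non-convex control, existential embeddings, and 1-bounded entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gangbo, Jekel, Nam and Palmer proved that convex matrix control problems converge to free control problems, and raised the question of which ambient von Neumann algebra is correct without convexity. We show that no ambient algebra is correct, and that restricting to the free Brownian filtration fails in the opposite direction. In particular, the Biane–Capitaine–Guionnet large deviation lower bound is not sharp. The same construction shows that no free group factor embeds existentially in a matrix ultraproduct, and that there is a von Neumann algebra whose 1-bounded entropy is positive and finite.

## 1. Results

### Non-convex control and large deviations

Let $W$ be an $N$-tuple of independent $n\times n$ Hermitian Brownian motions, with $W_1$ a GUE tuple. Put $J(\alpha)=\frac12\int_0^1\|\alpha_t\|_2^2\,dt$. For a bounded function $g$ of the non-commutative law, the Boué–Dupuis formula gives
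$$V_n(g):=\inf_\alpha\mathbb E\Big[J(\alpha)+g\Big(W_1+\int_0^1\alpha\Big)\Big]=-\frac1{n^2}\log\mathbb E\,e^{-n^2g(W_1)}.$$
Identifying the limit for all continuous $g$ is the large deviation problem for GUE tuples.

Replacing $W$ by a free Brownian motion $S$ gives two kinds of candidate.

- $V_{\rm Br}(g)$ is the infimum over *Brownian controls*, those adapted to the filtration generated by $S$.
- $V_{\mathcal A}(g)$ is the infimum over all filtrations, compatible free Brownian motions and adapted controls in a tracial von Neumann algebra $\mathcal A$. This is $\widetilde V_{\mathcal A}(0,0)$ in [GJNP].

For $E$-convex $g$, these all equal $\lim V_n(g)$ [GJNP]; see also [Dab, J1]. In general, Biane, Capitaine and Guionnet [BCG] proved large deviation upper and lower bounds with different rate functions. Their upper bound gives $\chi\le\chi^*$, which can be strict even when $\chi$ is finite [OAI, J3]. Jekel [J2] obtained a control formula along each ultrafilter, using a filtration built from the matrices themselves. These results left open whether the lower bound is sharp, and whether $V_n\to V_{\rm Br}$, which would give a full large deviation principle.

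For the law $\mu$ of a bounded tuple and a sufficiently large cutoff $R$, set
$$I(\mu)=-\inf_{\mathcal O\ni\mu}\limsup_n n^{-2}\log\mathbb P\big(\|W_1\|_\infty\le R,\ \mathrm{law}(W_1)\in\mathcal O\big),$$
$$I_{\rm Br}(\mu)=\sup_{\mathcal O\ni\mu}\inf\Big\{J(\alpha):\alpha\text{ Brownian},\ \mathrm{law}\Big(S_1+\int_0^1\alpha\Big)\in\mathcal O\Big\}.$$
Here $\mathcal O$ is open in the weak-$*$ topology of [GJNP], given by the moments of $\arctan X$. Up to a constant, $I(\mu)=\frac12\sum_j\mu(x_j^2)-\chi(\mu)$.

**Theorem A.** *Let $K>0$.*

1. *There are $N$ and a bounded, $\|\cdot\|_2$-Lipschitz, weak-$*$ continuous $g$ such that, for every $\mathcal A$ containing an $N$-dimensional free Brownian motion,*
$$V_{\mathcal A}(g)+K\le\liminf_nV_n(g)\le\limsup_nV_n(g)\le V_{\rm Br}(g)-K.$$
2. *There is a law $\mu$ of a bounded tuple with $I(\mu)<\infty$ and $I_{\rm Br}(\mu)\ge I(\mu)+K$.*

The problem in (1) satisfies every hypothesis of [GJNP] except convexity of $g$. The lower bound of [BCG] uses free diffusions that live in the Brownian filtration (see [GJNP, §6]), so its rate function is at least $I_{\rm Br}$. By (2), it is not sharp.

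### Existential embeddings

An inclusion $Q\subset\mathcal M$, with $Q$ separable, is *existential* if every separable intermediate algebra embeds in $Q^\omega$, extending the diagonal embedding of $Q$.

Hayes, Jekel and Kunnawalkam Elayavalli conjectured that polynomial optimization problems with Haar random unitary data converge to the corresponding problems in a free group factor. Equivalently, the random embedding into a matrix ultraproduct should be existential [HJK1, Conjecture 1.2, Theorem 1.3]. They noted that a stochastic version would give the large deviation principle. Even the existence of one existential embedding was open [KE, Problem 13]. Peterson [Pet] excluded existential embeddings in the reverse direction.

**Theorem B.** *Let $Q$ be $L(\mathbb F_t)$ with $t\in\{2,3,\dots,\infty\}$, or a free product of two separable $\mathrm{II}_1$ factors. No embedding of $Q$ into a matrix ultraproduct is existential. In particular, Conjecture 1.2 of [HJK1] fails in every rank at least two.*

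### 1-bounded entropy

The 1-bounded entropy $h$ of Jung and Hayes [Jun, Hay] counts microstates up to unitary conjugation at speed $n^2$. All previously computed values were $-\infty$, $0$ or $\infty$. Whether other values occur was an open problem; see [HJK2].

**Theorem C.** *There is a separable tracial von Neumann algebra $M$ with $0<h(M)<\infty$.*

### Scope and method

We do not decide whether $V_n(g)$ always converges, or whether the limsup in $\chi$ is a limit. The number $N$ in Theorem A is large.

We build a non-commutative polynomial with random coefficients that behaves like a system of $p$-spin Hamiltonians on $U(n)$. It has exponentially many approximate zeros. They are isolated from one another, so they cannot be produced continuously from the noise.

This is the overlap gap method of Gamarnik–Sudan [GS], with many symmetric copies as in Rahman–Virág [RV]. Lemma 1 is a nonlinear form of the random quantum expander property [Has]. Lemma 7 is Shannon's random coding argument, combined with Frieze's method of boosting a second moment bound by concentration [Fri].

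## 2. Conventions

Traces are normalized, and $c,C$ denote positive absolute constants. For arrays, $\|x\|_2^2=\sum_i\|x_i\|_2^2$. For $r$-tuples we also use
$$\|z\|_{(1)}=\tfrac1r\textstyle\sum_k\|z_k\|_1\ \le\ \|z\|_{(2)}=r^{-1/2}\|z\|_2 .$$
Let $\kappa_R$ be clipping to $[-R,R]$, and $\kappa=\kappa_1$. A Ginibre matrix is $(B'+iB'')/\sqrt2$, with $B',B''$ independent GUE matrices. "W.h.p." means with probability tending to one. All other parameters are fixed before $n\to\infty$, and estimates are asserted for large $n$.

We use the following standard facts; see [AGZ] for (F1) and (F4).

**(F1)** An $\ell$-Lipschitz function $f$ of independent GUE or Ginibre matrices satisfies $\mathbb P(\pm(f-\mathbb Ef)\ge t)\le e^{-n^2t^2/2\ell^2}$.

**(F2)** Functional calculus preserves Lipschitz constants in $\|\cdot\|_2$. For self-adjoint contractions, $\|x-y\|_2\le2\|e^{ix}-e^{iy}\|_2$.

**(F3)** A subset of a ball of radius $\rho$ in $\mathbb R^k$ has a $t$-net of size at most $(1+2\rho/t)^k$.

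**(F4)** GUE and Ginibre matrices have norm at most $3$ w.h.p. Independent ones are asymptotically free, in probability, from each other and from bounded deterministic matrices. By passing to subsequences, this is uniform in the deterministic matrices.

**(F5)** For a GUE matrix $Y$ and any $y$, we have $\mathbb P(\|Y-y\|_1\le t)\le(Ct)^{n^2}$.

To see (F5), normalize volume so that the GUE density is $e^{-n^2\|Y\|_2^2/2}$. The Euclidean unit ball then has volume at most $e^{n^2/2}$, and the operator norm unit ball has volume at least $\frac123^{-n^2}$. The polar of the latter is the $\|\cdot\|_1$-ball, so the Blaschke–Santaló inequality gives (F5).

## 3. The random code

Let $\nu$ be the semicircle law and put $\varphi(x)=\exp(2\pi i\int_0^xd\nu)$. This function is $2$-Lipschitz, is constant outside $[-2,2]$, and sends a semicircular element to a Haar unitary.

Fix integers $r,p,d$. Let $A=(A_{il})_{i\le d,\,l\le2p}$ be self-adjoint, put $a_{il}=\varphi(A_{il})$, and let $G$ be an $r\times d$ array. For unitaries $u,v$, define
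$$\Psi_i(u)=d^{-1/2}\,u\,a_{i1}\,u^*a_{i2}\cdots u\,a_{i,2p-1}\,u^*a_{i,2p},$$
$$F(u)=G\Psi(u),\qquad q(u,v)=|\tau(u^*v)|^{2p}.$$
The column $\Psi(u)$ satisfies $\Psi(u)^*\Psi(u)=1$ and is $2p$-Lipschitz in $u$. If $G$ is a Ginibre array, then for fixed $A$ and $u$ the tuple $F(u)$ consists of $r$ independent Ginibre matrices.

Call a matrix array $A$ *$\varepsilon$-good* if
$$\|\Psi(u)^*\Psi(v)-q(u,v)1\|_2\le\varepsilon\qquad\text{for all }u,v\in U(n).$$

**Lemma 1.** *Given $p,\varepsilon,b$, if $d$ is large enough, a GUE array $A$ is $\varepsilon$-good with probability at least $1-e^{-bn^2}$.*

*Proof.* By conjugation invariance, each $a=a_{il}$ satisfies
$$\mathbb E[a^*xa]=\operatorname{tr}x+\theta_n(x-\operatorname{tr}x),\qquad\theta_n=\frac{n^2\,\mathbb E|\operatorname{tr}a|^2-1}{n^2-1}\to0.$$
The matrix $\Psi(u)^*\Psi(v)$ is an average of $d$ independent unitaries. In the $i$th one, integrate $a_{i1},a_{i2},\dots$ in turn. This produces the factors $\operatorname{tr}(u^*v)$ and $\operatorname{tr}(uv^*)$ alternately, so the mean is $q(u,v)1+o(1)$, uniformly in $u,v$.

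Hence $Z(u,v)=\|\Psi(u)^*\Psi(v)-q(u,v)1\|_2$ has mean at most $d^{-1/2}+o(1)\le\varepsilon/3$. It is $\sqrt{32p/d}$-Lipschitz in $A$, so
$$\mathbb P\big(Z(u,v)>2\varepsilon/3\big)\le e^{-cd\varepsilon^2n^2/p}.$$
It is also $4p$-Lipschitz in each of $u,v$. Take a union bound over the at most $(Cp/\varepsilon)^{4n^2}$ pairs from an $\varepsilon/(24p)$-net. ∎

**Lemma 2.** *Let $A$ be $r^{-2}$-good and let $G$ be Ginibre. With probability at least $1-p^{-4n^2}$, all unitaries $u,v$ with $\|u-v\|_2\le1/(r\sqrt p)$ satisfy*
$$\|F(u)-F(v)\|_{(1)}\le\frac Cr\sqrt{1+\frac{\log p}{r}}.$$

*Proof.* Since $1-q(u,v)\le p\|u-v\|_2^2$, goodness gives $\|\Psi(u)-\Psi(v)\|_2\le2/r$.

For a fixed column $x$, the function $G\mapsto\|Gx\|_{(1)}$ has mean at most $\|x\|_2$ and Lipschitz constant at most $\|x\|_2/\sqrt r$. For $j\ge0$, choose a $2^{-j}/r$-net $\mathcal N_j$ of $\Psi(U(n))$ with at most $e^{2n^2\ell_j}$ points, where $\ell_j=\log(5pr2^j)$. Set $\mathcal N_{-1}=\emptyset$. By (F1),
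$$\|G(x-x')\|_{(1)}\le\big(1+4\sqrt{\ell_j/r}\big)\|x-x'\|_2$$
for all $j$ and all $x,x'\in\mathcal N_j\cup\mathcal N_{j-1}$, except with probability $\sum_j4e^{-4n^2\ell_j}\le p^{-4n^2}$. Sum this inequality along the successive net approximations to $\Psi(u)$ and $\Psi(v)$, joined at level $0$. ∎

**Lemma 3.** *For a GUE matrix $Y$, a fixed unitary $v$ and $0<b\le\frac12$,*
$$\mathbb P\big(\|Y\|_\infty\le3,\ q(e^{iY/3},v)>b\big)\le\big(C\log(1/b)/p\big)^{n^2/2}.$$

*Proof.* Put $t^2=\log(1/b)/p$. If $q(u,v)>b$, then $|\operatorname{tr}u^*v|>1-t^2/2$, so $u$ is within $t$ of the circle $\mathbb Tv$. Thus $u$ lies in one of $\lceil C/t\rceil$ balls of radius $2t$. By (F2), each corresponding set of matrices $Y$ has diameter at most $24t$. Apply (F5). ∎

## 4. The overlap gap

In Sections 4–6, $r$ is sufficiently large and
$$p=\lceil e^{r^2}\rceil,\qquad m=r^2,\qquad\varepsilon=r^{-3}.$$
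Choose $d$ by Lemma 1 with $b=4r^2$.

Fix $\sigma\in\{0,1\}$ and $\theta\in[0,1]$. We use $\sigma=0$ for zeros of $F$ and $\sigma=1$ for collisions. For unitaries $(u_j,v_j)_{j\le2m}$, put
$$\Gamma_{jl}=\theta_{jl}\big[q(u_j,u_l)+\sigma\big(q(v_j,v_l)-q(u_j,v_l)-q(v_j,u_l)\big)\big],$$
where $\theta_{jj}=1$ and $\theta_{jl}=\theta$ for $j\ne l$. Call the family a *cluster* if:

1. $\|u_j-u_1\|_2$ and $\|v_j-v_1\|_2$ are at most $2/\sqrt p$ for all $j$.
2. For some $\gamma_1\ge\gamma_0+\frac14$, all diagonal entries of $\Gamma$ are within $\varepsilon$ of $\gamma_1$, and all other entries are within $\varepsilon$ of $\gamma_0$.

**Lemma 4.** *Let $A$ be $\varepsilon$-good, let $G^0,\dots,G^{2m}$ be independent Ginibre arrays, and put*
$$F^j(u)=(\sqrt\theta\,G^0+\sqrt{1-\theta}\,G^j)\Psi(u).$$
*With probability at least $1-e^{-3r^2n^2}$, every cluster in $U(n)$ satisfies*
$$\max_j\|F^j(u_j)-\sigma F^j(v_j)\|_{(1)}\ge\tfrac1{10}.$$

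*Proof.* First fix one cluster. Let $\mathbf G=(G^0,\dots,G^{2m})$ and
$$x_j=(\sqrt\theta\,e_0+\sqrt{1-\theta}\,e_j)\otimes(\Psi(u_j)-\sigma\Psi(v_j)).$$
Then $\mathbf Gx_j=F^j(u_j)-\sigma F^j(v_j)$, and goodness gives $\|x_j^*x_l-\Gamma_{jl}1\|_2\le4\varepsilon$. For $j\le m$, the differences $z_j=x_{2j}-x_{2j-1}$ have operator norm at most $4$ and satisfy
$$\|z_j^*z_l-\gamma^2\delta_{jl}1\|_2\le20\varepsilon,\qquad\gamma^2=2(\gamma_1-\gamma_0)\ge\tfrac12.\tag{1}$$

Let $Z=\frac1m\sum_j\|\mathbf Gz_j\|_{(1)}$. Each entry of $\mathbf Gz_j$ is distributed as $g(z_j^*z_j)^{1/2}$, with $g$ Ginibre. Since $\mathbb E\operatorname{tr}|g|^2=1$ and $\mathbb E\operatorname{tr}|g|^4=2$, Hölder's inequality gives $\mathbb E\|g\|_1\ge2^{-1/2}$. By (1), $\|(z_j^*z_j)^{1/2}-\gamma\|_2\le30\varepsilon$. Hence $\mathbb EZ\ge\frac12-30\varepsilon$.

By duality, $Z$ is the supremum, over contractions $w_{kj}$, of the linear functionals
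$$\mathbf G\mapsto\frac1{rm}\sum_k\operatorname{Re}\operatorname{tr}\Big(\mathbf G_k\sum_jz_jw_{kj}\Big),$$
where $\mathbf G_k$ is the $k$th row. Their squared norms are at most
$$\frac1{rm^2}\sum_{j,l}\|z_j^*z_l\|_2\le\frac{16m+20\varepsilon m^2}{rm^2}\le\frac{17}{rm}.$$
Thus $\mathbb P(Z\le\frac14)\le e^{-crmn^2}$.

Now cover $U(n)$ by $(3\sqrt p)^{2n^2}$ balls of radius $1/\sqrt p$. Partition each concentric ball of radius $3/\sqrt p$ into $(Cr)^{2n^2}$ cells of diameter at most $1/(r\sqrt p)$. Classify clusters by the balls containing $u_1,v_1$ and the cells containing each $u_j,v_j$. There are at most
$$(3\sqrt p)^{4n^2}(Cr)^{8mn^2}\le e^{Cm(\log r)n^2}$$
classes. Choose one cluster from each nonempty class.

Except with probability $e^{-cr^3n^2}$, every chosen cluster has $Z>\frac14$, and hence some $\|\mathbf Gx_j\|_{(1)}>\frac18$. Apply Lemma 2 to each $F^j$. Except with probability $2me^{-4r^2n^2}$, moving within a class changes these norms by at most $C/\sqrt r<\frac1{40}$. ∎

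## 5. Proof of Theorem A

### 5.1 From Brownian controls to matrices

Call a Brownian control *simple* if it is constant on the intervals of a finite partition, and each value is a tuple of self-adjoint polynomials in finitely many $\kappa_3(S_t^j)$, with $t$ at most the left endpoint. Simple controls are $L^2$-dense among Brownian controls.

Substituting $W$ for $S$ in a simple control gives a bounded adapted matrix control. By (F4), its expected cost converges, and the joint non-commutative laws of the controlled process converge in probability.

We use the following entropy inequality for any subset of the coordinates of $W$, in any filtration in which $W$ is a Brownian motion. Let $E$ be a set known at time $s$, with $\mathbb P(W_t-W_s\in E\mid\mathcal F_s)\le e^{-bn^2}$. For bounded adapted $\alpha$,
$$b\,\mathbb P\Big(W_t-W_s+\int_s^t\alpha\in E\Big)\le\frac12\mathbb E\int_s^t\|\alpha\|_2^2+\frac{\log2}{n^2}.\tag{2}$$
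Indeed, let $\mathbb Q$ be the Girsanov measure removing this drift. The event $E'$ on the left has $\mathbb Q(E')\le e^{-bn^2}$, and the relative entropy is $H(\mathbb P|\mathbb Q)=\frac{n^2}2\mathbb E\int_s^t\|\alpha\|_2^2$. Now use $\mathbb P(E')\log(1/\mathbb Q(E'))\le H(\mathbb P|\mathbb Q)+\log2$.

### 5.2 A target that is expensive for Brownian controls

Take variables $X=(A,B,Y)$. Here $B$ consists of the $2rd$ self-adjoint variables defining $G=(B'+iB'')/\sqrt2$, and $Y$ is one further variable. Let $N_1=2pd+2rd$. For $\lambda$ large in terms of $r,p,d$, put
$$y=\lambda Y,\qquad u=e^{i\kappa(y)},\qquad\mathcal E(X)=\max\big\{20\|F(u)\|_{(1)},\ \sqrt p\,\|y-\kappa(y)\|_1\big\}.$$

**Proposition 5.** *If a Brownian control has $\mathcal E(X_1)<1$, its cost in the coordinates $(A,B,Y)$ is at least*
$$L:=\log\lambda+r^2/5.$$
*This remains true if $S$ has additional coordinates on which the control depends.*

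*Proof.* Since $\mathcal E$ is $L^2$-continuous, we may assume the control is simple. Let $s_0=1-\lambda^{-2}$. Write $J_1$ for the cost in $(A,B)$, and $J_2,J_3$ for the costs in $Y$ before and after $s_0$.

We have $\|Y_1\|_1<2/\lambda$ and $\|Y_1-Y_{s_0}\|_2\le(1+\sqrt{2J_3})/\lambda$. So $\|Y_{s_0}\|_1<(3+\sqrt{2J_3})/\lambda$, and this holds w.h.p. for the matrix process. By (F5) and (2),
$$J_2\ge\log\lambda-\log\big(C(1+\sqrt{J_3})\big)\ge\log\lambda-J_3/2-C.$$
The total cost is therefore at least $\log\lambda+J_1+J_3/2-C$. It suffices to prove that $J_3\ge r^2/2-C$ or $J_1\ge r^2$.

Branch the noise at time $s$, setting
$$S^{(j)}_t=S_{t\wedge s}+\widetilde S^j_t-\widetilde S^j_{t\wedge s}\qquad(j\le2m),$$
where the $\widetilde S^j$ are free copies of $S$. Run the control on each branch, obtaining terminal values $A^j,G^j,y_j,u_j$. The branches are exchangeable. The function $\rho(s)=\|u_1-u_2\|_2$ is continuous and $\rho(1)=0$. We branch the matrix noise in the same way, using independent copies.

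*Case 1: $\rho(s_0)<p^{-1/2}$.* Take $s=s_0$. By (F2) and $\mathcal E<1$, we have $\|y_1-y_2\|_1<4/\sqrt p$. In the matrix model, enlarge the filtration of the first branch so that the entire second branch is known at time $s_0$.

W.h.p. the increment $Y_1-Y_{s_0}$ of the first branch then lies in a $\|\cdot\|_1$-ball of radius $4/(\lambda\sqrt p)$ known at time $s_0$. The uncontrolled increment is a GUE matrix divided by $\lambda$. Hence (F5) and (2) give $J_3\ge\frac12\log p-C\ge r^2/2-C$.

*Case 2: $\rho(s_0)\ge p^{-1/2}$.* Choose $s\in[s_0,1]$ with $\rho(s)=p^{-1/2}$, and suppose $J_1<r^2$. Put $b_1=\sqrt{N_1}+\sqrt2\,r$. The tuples $(A^j,G^j)$ have $L^2$-norm at most $b_1$ and mutual distances at most $2b_1/\lambda$. Moreover, $\Psi$ is Lipschitz in $A$, and
$$\|G\Psi-G'\Psi'\|_{(1)}\le\|G-G'\|_2+\|G'\|_2\|\Psi-\Psi'\|_2.$$
So if $\lambda$ is large enough, independently of the control,
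$$\|G^1\Psi_{A^1}(u_j)\|_{(1)}<\tfrac1{10}\qquad\text{for all }j.\tag{3}$$

By exchangeability, $\tau(u_j^*u_l)$ is real. For $j\ne l$ it follows that $q(u_j,u_l)=(1-\frac1{2p})^{2p}\le1/e$. Thus the matrix family $(u_j,u_j)_j$ is w.h.p. a cluster, with $\sigma=0$ and $\theta=1$, satisfying (3).

By Lemmas 1 and 4, the set of $(A,G)$ admitting such a cluster has Gaussian measure at most $2e^{-3r^2n^2}$. The controlled pair $(A^1,G^1)$ lies in this set w.h.p. By (2), $J_1\ge3r^2$, a contradiction. ∎

### 5.3 The same target is cheap for matrices

We claim that a GUE tuple satisfies
$$\mathbb P\big(\|X\|_\infty\le9,\ \mathcal E(X)\le\tfrac14\big)\ge e^{-n^2(\log\lambda+Cr)}.\tag{4}$$
A linear contraction with Jacobian $\Delta$ maps a set of Gaussian measure at least $\frac12$ onto a set of measure at least $\Delta/2$. Applying this to $Y\mapsto Y/(3\lambda)$ gives
$$\mathbb P(\|A\|_\infty\le3,\ \|y\|_\infty\le1)\ge\tfrac12(3\lambda)^{-n^2}.$$

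Condition on such $A,Y$. With probability at least $\frac12$, all entries of $G$ and $G\Psi(u)$ have norm at most $3$. The contraction
$$G\mapsto G-\tfrac{239}{240}\,G\Psi(u)\Psi(u)^*$$
has Jacobian $240^{-2rn^2}$ and divides $F(u)$ by $240$. On the image of this event, $\|G_{ki}\|_\infty\le6$ and $\|F(u)\|_{(1)}\le\frac1{80}$. This proves (4).

Choose $r$ so large that $\log\lambda+Cr\le L-K$; this condition does not involve $\lambda$. Let $\psi$ be the piecewise linear function equal to $0$ on $(-\infty,\frac14]$ and $1$ on $[\frac12,\infty)$. Define
$$g_1(X)=L\,\psi\big(\mathcal E(\kappa_R(X))\big).$$
Here $R\ge9$ is chosen so that clipping changes $\mathcal E$ by at most $\frac12$ whenever $\|X\|_2\le\sqrt{N_1+1}+\sqrt{2L}$. This is possible because clipping does not change $\Psi(u)$, and $\|x-\kappa_R(x)\|_1\le\|x\|_2^2/R$.

The function $g_1$ is bounded, Lipschitz and weak-$*$ continuous. By (4), $0\le V_n(g_1)\le L-K$. By Proposition 5, every Brownian control ending in $\{g_1<L\}$ costs at least $L$ in these coordinates.

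The laws with $\|X\|_\infty\le9$ and $\mathcal E\le\frac14$ form a compact set. By (4) and a finite subcover argument, one of them satisfies $I(\mu)\le L-K$. It has the open neighborhood $\{g_1<L\}$, so $I_{\rm Br}(\mu)\ge L$. This proves part (2).

### 5.4 A target that is too cheap in every ambient algebra

As in [OAI], we exploit a hidden structure with few parameters. Add variables $Z_1,\dots,Z_D$ and $T=(T',T'')$, and put
$$w_i(T)=\varphi(T')^i\varphi(T'')\varphi(T')^{-i},\qquad H=\frac1D\sum_i\tau\big(\kappa_3(Z_i)\operatorname{Im}w_i(T)\big).$$
Let
$$c_0=2^{-1/2}\int x\operatorname{Im}\varphi(x)\,d\nu>0,\qquad b=Dc_0^2/32,\qquad g_2=-b\,\psi(H/c_0).$$

For GUE matrices, conditionally on $T$, the function $H$ is centered and $D^{-1/2}$-Lipschitz. Hence $\mathbb P(H\ge c_0/4)\le e^{-bn^2}$. It follows that $1\le\mathbb Ee^{-n^2g_2}\le2$, so $V_n(g_2)\to0$. By (2), a Brownian control ending in $\{g_2<0\}$ costs at least $b$ in the coordinates $(Z,T)$.

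For $g=g_1+g_2$, independence gives $V_n(g)=V_n(g_1)+V_n(g_2)$. Therefore
$$0\le\liminf V_n(g)\le\limsup V_n(g)\le L-K,\qquad V_{\rm Br}(g)\ge L.$$

It remains to prove $V_{\mathcal A}(g)\le-K$. The algebra $\mathcal A$ contains $L(\mathbb F_\infty)$, and hence a semicircular pair $T^0$ and a free Brownian motion $\widetilde S$ free from it. The $w_i(T^0)$ are free Haar unitaries. So $w_i(T^0)=\varphi(\zeta_i)$ for a free semicircular family $\zeta$ in $W^*(T^0)$. Set
$$S_t^{Z_i}=\widetilde S_t^{Z_i}+\min(2t,1)\big(2^{-1/2}\zeta_i-\widetilde S_{1/2}^{Z_i}\big),$$
and $S=\widetilde S$ in all other coordinates. This is a semicircular process with Brownian covariance. It is compatible with the filtration given by its natural filtration for $t<\frac12$, and by $W^*(T^0,\widetilde S_s:s\le t)$ for $t\ge\frac12$.

Control only $T$, and only on $[\frac12,1]$, by
$$\alpha_t=\frac{T^0-T_t}{1+\delta-t},\qquad\delta=D^{-4}.$$
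Then $d\alpha_t=-dS_t^T/(1+\delta-t)$, so $\|\alpha_t\|_2^2\le12+2/(1+\delta-t)$. Consequently $J\le3+4\log D$ and $\|T_1-T^0\|_2\le4D^{-2}$.

Each $w_i$ is $CD$-Lipschitz, and $\tau(S_1^{Z_i}\operatorname{Im}w_i(T^0))=c_0$. Thus $H\ge c_0-C/D$ at time one. For large $D$,
$$V_{\mathcal A}(g)\le L+3+4\log D-Dc_0^2/32\le-K.\qquad∎$$

## 6. Proof of Theorem B

We show that free products violate a pigeonhole principle which holds in matrix algebras. Let $A$ be a semicircular array and $G$ a circular array, with all entries free. Put $M=M_0*W^*(A,G)$, where $M_0$ is separable and Connes-embeddable.

**Proposition 6.** *If $u,v\in M$ are unitaries with $q(u,v)<\frac16$, then $\|F(u)-F(v)\|_{(1)}\ge\frac1{10}$.*

*Proof.* Suppose not. By $L^2$-approximation, we may assume $u=e^{iP}$ and $v=e^{iP'}$, where $P,P'$ are self-adjoint $*$-polynomials in $A$, $G$ and a finite tuple from $M_0$.

Take new free circular arrays $G^0,\dots,G^{2m}$. Define $u_j,v_j$ by substituting $\sqrt\theta\,G^0+\sqrt{1-\theta}\,G^j$ for $G$. This family is exchangeable, and $\|F^j(u_j)-F^j(v_j)\|_{(1)}<\frac1{10}$ for all $j$.

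The function $\rho(\theta)=\max(\|u_1-u_2\|_2,\|v_1-v_2\|_2)$ is continuous and vanishes at $1$. If $\rho(\frac12)\le p^{-1/2}$, take $\theta=\frac12$. Otherwise choose $\theta$ with $\rho(\theta)=p^{-1/2}$. In that case, as in Proposition 5, one of $q(u_1,u_2)$ and $q(v_1,v_2)$ is at most $1/e$.

In both cases, with $\sigma=1$, the off-diagonal entries of $\Gamma$ have a common value $\gamma_0\le1+1/e$. The diagonal entries equal
$$\gamma_1=2-2q(u,v)>\tfrac53>\gamma_0+\tfrac14.$$

Replace the tuple from $M_0$ by deterministic microstates, and the other variables by independent GUE and Ginibre matrices. By (F4), we obtain w.h.p. a cluster violating the conclusion of Lemma 4. Since $A$ is good w.h.p., this is a contradiction. ∎

Now suppose $M$ is embedded in a matrix ultraproduct $\mathcal M$. Lift $A,G$ to bounded sequences of matrices. The following estimates hold along the ultrafilter.

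Let $Y$ be GUE and $u=e^{iY/3}$. In the limit, $G$ is free from $(A,u)$, so $\|F(u)\|_{(2)}\to1$. Hence the event
$$\|Y\|_\infty\le3,\qquad\|F(u)\|_{(2)}\le2$$
has probability at least $\frac12$. Partition the $\|\cdot\|_{(2)}$-ball of radius $2$ into $C^{rn^2}$ cells of diameter at most $\frac1{20}$. By Cauchy–Schwarz, with probability at least $\frac14C^{-rn^2}$, two independent samples $u,v$ both satisfy this event and have images in the same cell.

By Lemma 3, the part of this probability with $q(u,v)>\frac17$ is at most $(C/p)^{n^2/2}$. That is smaller, since $p\ge e^{r^2}$. So $\mathcal M$ contains unitaries with
$$q(u,v)\le\tfrac17,\qquad\|F(u)-F(v)\|_{(1)}\le\tfrac1{20}.$$
Unitaries in $M^\omega$ lift to unitaries in $M$, so Proposition 6 excludes such a pair in $M^\omega$. Thus $M\subset\mathcal M$ is not existential.

Finally, suppose $Q\subset\mathcal M$ is existential, and take a projection $e\in Q$ of trace $1/k$. Then $eQe\subset e\mathcal Me$ is an existential inclusion into a matrix ultraproduct. The compression formulas of Voiculescu [Voi] and Dykema–Rădulescu [DR] state that
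$$L(\mathbb F_t)^{1/k}\cong L(\mathbb F_{1+k^2(t-1)}),\qquad(Q_1*Q_2)^{1/k}\cong Q_1^{1/k}*Q_2^{1/k}*L(\mathbb F_{k^2-1}).$$
For large $k$, the algebra $eQe$ therefore has the form $M_0*W^*(A,G)$. Here $M_0$ is Connes-embeddable because it lies in $e\mathcal Me$. This is a contradiction. ∎

## 7. Proof of Theorem C

Let $M$ be generated by countably many contractions with joint law $\mu$. For a neighborhood $\mathcal O$ of $\mu$, its *microstates* are the families in $M_n$, of norm at most $2$, with law in $\mathcal O$. For a finite set $\mathcal F$ of generators, let $K_n(\mathcal O,\mathcal F,\varepsilon)$ be the least number of unitary orbits whose $\varepsilon$-neighborhoods in $\|\cdot\|_2$ cover the $\mathcal F$-coordinates of these microstates. Then
$$h(M)=\sup_{\mathcal F,\varepsilon}\ \inf_{\mathcal O}\ \limsup_n n^{-2}\log K_n(\mathcal O,\mathcal F,\varepsilon),$$
and this is independent of the generators [Hay].

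We repeatedly encode matrices by fewer parameters at higher precision, keeping the total information bounded. In this section *contraction* means self-adjoint contraction, and $r,p,d,m$ are chosen afresh.

### 7.1 Covering by the code

Call a contraction $x\in M_m(M_n)$ *flat* if every $n\times n$ block of $x-\operatorname{tr}x$ has norm at most $C_1/\sqrt{2m}$.

For a suitable absolute $C_1$, a Haar conjugate of any contraction is flat w.h.p. Indeed, by concentration on the sphere, its quadratic form at a fixed unit vector deviates from $\operatorname{tr}x$ by $t$ with probability at most $2e^{-cmnt^2}$. Take a union bound over $\frac14$-nets, of size $9^{4n}$, in the unit sphere of each sum of two coordinate copies of $\mathbb C^n$.

Let $(E_b)_{b\le m^2}$ be the standard self-adjoint orthonormal basis of $(M_m,\operatorname{tr})$. A flat $x$ can be written
$$x=(\operatorname{tr}x)1+\frac1m\sum_bE_b\otimes z_b,\qquad z_b=z_b^*,\quad\|z_b\|_\infty\le C_1.\tag{5}$$
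For self-adjoint $y$, put $\xi(y)=\sqrt2\operatorname{Re}F(e^{iy})$.

**Lemma 7.** *There is an absolute $C_0$ with the following property. Let $0<\eta\le\frac12$, let $r$ be large in terms of $\eta$, and put $p=\lceil(C_0/\eta)^{2r}\rceil$. Let $A$ be $r^{-2}$-good, let $G$ be Ginibre, and let $z$ be a self-adjoint $r$-tuple with norms at most $C_1$. Then w.h.p., uniformly in $A$ and $z$, some contraction $y$ satisfies $\|\xi(y)-z\|_{(2)}\le\eta/2$.*

*Proof.* Let $\mathcal Y$ be a maximal family of contractions with $q(e^{iy},e^{iy'})\le r^{-2}$ for distinct members. Lemma 3 gives $|\mathcal Y|\ge(\sqrt p/r)^{n^2}$. Set
$$\beta=\big(4(C_1+2)/\eta\big)^2,\qquad w_y=\exp\big(-\tfrac12\beta n^2\|\xi(y)-z\|_2^2\big).$$

Each $\xi(y)$ is a GUE tuple, so $w:=\mathbb Ew_y\ge(c\eta)^{rn^2}$. Choosing $C_0$ large ensures $|\mathcal Y|w\ge1$. Under the probability measure tilted by $w_y$, the tuple $\xi(y)-z$ is $-z/(1+\beta)$ plus a GUE tuple divided by $\sqrt{1+\beta}$. Therefore
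$$Z=\sum_{y\in\mathcal Y}w_y\,\mathbf 1\{\|\xi(y)-z\|_{(2)}\le\eta/4\}$$
has mean at least $|\mathcal Y|w/2$.

For $y\ne y'$, put $P=\Psi(e^{iy})^*\Psi(e^{iy'})$, so that $\|P\|_2\le2r^{-2}$. The Gaussian vector $n(\xi(y),\xi(y'))$ has covariance $\Sigma=1+\mathcal T$. The operator $\mathcal T$ is block off-diagonal, with blocks acting coordinatewise by $x\mapsto\operatorname{Re}(Px)$ and $x\mapsto\operatorname{Re}(P^*x)$. Each of these two maps has Hilbert–Schmidt norm at most $n\|P\|_2$. Hence the unnormalized trace norm of $\mathcal T$ is at most $2rn^2\|P\|_2$.

For $\bar z=n(z,z)$, we also have $\|\bar z\|_2\|\mathcal T\bar z\|_2\le2C_1^2rn^2\|P\|_2$. Gaussian integration gives
$$\mathbb E[w_yw_{y'}]=\det(1+\beta\Sigma)^{-1/2}\exp\Big(-\frac\beta2\big\langle\bar z,(1+\beta\Sigma)^{-1}\bar z\big\rangle\Big)\le w^2e^{C\beta n^2/r}.$$
The inequality compares with $\Sigma=1$, using the trace norm bound for the determinant and the resolvent identity for the exponent.

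Since $w_y\le1$, the second moment inequality yields $\mathbb P(Z>0)\ge\frac18e^{-C\beta n^2/r}$. The function $\min_{y\in\mathcal Y}\|\xi(y)-z\|_{(2)}$ is $\sqrt{2/r}$-Lipschitz in $G$. If its mean exceeded $3\eta/8$, (F1) would give $\mathbb P(Z>0)\le e^{-cr\eta^2n^2}$, which is impossible for large $r$. A second application of (F1) finishes the proof. ∎

### 7.2 One encoding step

An *expression* is a uniform limit of non-commutative polynomials on tuples of contractions. Expressions are uniformly $\|\cdot\|_2$-continuous, independently of the algebra.

**Lemma 8.** *Given $\eta,\varepsilon\in(0,\frac12]$, there is $r$ such that every sufficiently large multiple $m$ of $r$ admits:*

- *an integer $N\le m^2/2$ and precisions $\eta_1,\dots,\eta_N\in(0,\frac12]$;*
- *an $m\times m$ matrix $\Phi$ of expressions, sending $N$ contractions to a contraction;*
- *a closed set of laws of $N$ contractions, called stable laws.*

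*These satisfy the following, for large $n$ and an absolute constant $C$.*

**(a)** *$m^{-2}\sum_i\log(1/\eta_i)\le\log(1/\eta)+C$.*

**(b)** *For each flat $x\in M_{mn}$ there is a tuple $w$ of contractions in $M_n$ such that every tuple $w'$ of contractions with $\|w'_i-w_i\|_2\le\eta_i$ is stable and satisfies $\|\Phi(w')-x\|_2\le\eta$.*

**(c)** *For some open set $\mathcal O$ containing the stable laws, all $\Phi(w)$ with $w\in M_n^N$ and $\mathrm{law}(w)\in\mathcal O$ lie within $\varepsilon$ of a set of at most $(C/\eta)^{m^2n^2}$ contractions.*

*Proof.* Choose $r$ large, with $\delta=r^{-1/3}\le\min(\eta,\varepsilon)/18$. Take $p$ as in Lemma 7, and $d$ such that $A$ is $r^{-2}$-good w.h.p. Write $\Theta=(A,B)/3$, a tuple of length $N_1=2pd+2rd$, and set
$$f_\Theta(y)=\kappa_{C_1}(\xi(y)),\qquad\rho=\frac1{r\sqrt p}.$$

Clipping is monotone and $1$-Lipschitz. The joint spectral measure of left multiplication by $a$ and right multiplication by $b$ therefore gives
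$$\|\kappa_{C_1}a-\kappa_{C_1}b\|_2^2\le\tau\big((\kappa_{C_1}a-\kappa_{C_1}b)(a-b)\big)\le2C_1\|a-b\|_1.$$
Since $r^{-1}\log p$ is bounded in terms of $\eta$, Lemma 2 shows that for large $r$, Gaussian parameters satisfy w.h.p.
$$\|y-y'\|_2\le\rho\quad\Longrightarrow\quad\|f_\Theta(y)-f_\Theta(y')\|_{(2)}\le\delta.\tag{6}$$
Choose $\rho'\le\delta$ such that changing each contraction in $\Theta$ by at most $\rho'$ changes $f_\Theta(y)$ by at most $\delta$, uniformly in $y$.

The input is $w=(x_0,\Theta,y_1,\dots,y_{m^2/r})$. Give each $y_l$ precision $\rho$, and the other $N_1+1$ variables precision $\rho'$. Let $(z_b)$ be the concatenation of the tuples $f_\Theta(y_l)$, and define
$$\Phi(w)=\kappa\Big(1\otimes x_0+\frac1m\sum_bE_b\otimes z_b\Big).$$
The same $\Theta$ serves all $l$, and neither $N_1$ nor $\rho'$ depends on $m$. Since $r^{-1}\log(1/\rho)\le\log(1/\eta)+C$, both (a) and $N\le m^2/2$ hold for large $m$.

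Call $w$ stable if
$$\max_l\big\|f_\Theta(y_l+\tfrac\rho2s)-f_\Theta(y_l)\big\|_{(2)}\le4\delta,$$
where $s$ is a semicircular element free from $w$. The left side is a continuous function of the law of $w$. Let $\mathcal O$ be the set where it is less than $5\delta$.

For (b), take $x_0=(\operatorname{tr}x)1$ and split the $z_b$ in (5) into groups of $r$. By Lemma 7, we can choose contractions $\Theta$ satisfying (6), and contractions $y_l$ such that $f_\Theta(y_l)$ is within $\eta/2$ of the $l$th group. Replacing $w$ by $w'$ adds an error of at most $3\delta$. Also, $f_{\Theta'}$ satisfies (6) with $3\delta$ in place of $\delta$. Applying this to a GUE perturbation and using (F4) shows that $w'$ is stable.

For (c), replace $(x_0,\Theta)$ by a point $(\bar x_0,\bar\Theta)$ of a coordinatewise $\rho'$-net of size at most $(3/\rho')^{(N_1+1)n^2}$. If $w$ has law in $\mathcal O$, then (F4) shows that, for GUE $Y$, the matrix $y_l+\frac\rho2Y$ belongs with probability at least $\frac12$ to
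$$\big\{y':\|y'\|_2\le2,\ \|f_{\bar\Theta}(y')-f_{\bar\Theta}(y_l)\|_{(2)}\le8\delta\big\}.$$
This set has normalized volume at least $\frac12(\rho/2)^{n^2}$. Values of $f_{\bar\Theta}(y_l)$ more than $16\delta$ apart give disjoint sets. So the possible values have a $16\delta$-net of size at most $(C/\rho)^{n^2}$. The possible $\Phi(w)$ are thus covered, to accuracy $18\delta$, by
$$(3/\rho')^{(N_1+1)n^2}(C/\rho)^{m^2n^2/r}\le(C'/\eta)^{m^2n^2}$$
contractions, with $C'$ absolute, once $m$ is large. ∎

### 7.3 Iteration

Level $0$ consists of two variables, each with a small precision $\eta_0$. Put $k_0=1$.

Suppose level $j$ has $D_j$ variables with precisions $\eta_{j,i}$. Apply Lemma 8 separately to each variable, with a common $m=m_j$ and a tolerance $\varepsilon_j$ specified below. All the inputs together form level $j+1$. Let $\Phi_j$ be the combined map, and put $k_{j+1}=k_jm_j$. The quantities
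$$\theta_j=D_j/k_j^2,\qquad H_j=k_j^{-2}\sum_i\log(1/\eta_{j,i})$$
satisfy $\theta_{j+1}\le\theta_j/2$ and $H_{j+1}\le H_j+C\theta_j$. Hence $\sup_jH_j<\infty$.

Let $\mathcal C_j$ be the universal unital $C^*$-algebra on $D_j$ contractions. The maps $\Phi_j$ define unital homomorphisms $M_{k_j}(\mathcal C_j)\to M_{k_{j+1}}(\mathcal C_{j+1})$. Let $\mathcal C$ be the inductive limit. It is generated by the matrix units and variables of all levels.

Let $\mathcal F_j$ be the generators of levels at most $j$. They are matrices of expressions in the level-$j$ variables. Choose $\varepsilon_j$ so that changing each level-$j$ variable by $\varepsilon_j$ changes $\mathcal F_j$ by at most $2^{-j}$. This choice uses only levels already constructed.

Let $\mathcal K$ be the compact set of traces on $\mathcal C$ for which every input tuple at every level is stable. For $\mu\in\mathcal K$, let $M_\mu$ be the associated von Neumann algebra.

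*Upper bound.* Fix $\mu\in\mathcal K$ and $j$. We use the usual $\|\cdot\|_2$-stability of matrix units. After conjugation, an arbitrarily small perturbation and deletion of fewer than $k_{j+1}$ dimensions, a sufficiently accurate microstate for $\mu$ is a representation of $M_{k_{j+1}}(\mathcal C_{j+1})$. Its input tuples have size $\lfloor n/k_{j+1}\rfloor$ and laws in the open sets of Lemma 8(c). So, for a suitable neighborhood $\mathcal O$ of $\mu$,
$$K_n(\mathcal O,\mathcal F_j,2^{1-j})\le e^{n^2(H_j+C\theta_j)}.$$
Letting $j\to\infty$ gives $h(M_\mu)<\infty$.

*Lower bound.* Fix $J$. Call every level-$J$ tuple of matrix contractions *realizable*. For $j<J$, call a level-$j$ tuple realizable if it is unitarily conjugate to $\Phi_j(w)$ for a stable, realizable $w$.

In all large sizes divisible by $k_J/k_j$, every level-$j$ tuple is within the prescribed precisions of a realizable one. This follows by downward induction. Conjugate the tuple so that all its entries are flat, choose $w$ by Lemma 8(b), and approximate $w$ by a realizable $w'$. In particular, the realizable pairs are $2\eta_0$-dense among all pairs of contractions in $M_n$.

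Writing unitaries as $e^{i\pi y}$ shows that $U(n)$ has an $\eta_0$-net of size $(C/\eta_0)^{n^2}$. By (F5), a GUE pair divided by $3$ lies within $3\eta_0$ of a given orbit with probability at most $(C\eta_0)^{n^2}$. For small $\eta_0$, covering the realizable pairs therefore requires at least $e^{n^2}$ orbit neighborhoods of radius $\eta_0$.

Suppose $h(M_\mu)<1$ for every $\mu\in\mathcal K$. Then $\mathcal K$ is covered by finitely many open sets $\mathcal O_i$, each involving finitely many generators, with
$$\limsup_n n^{-2}\log K_n(\mathcal O_i,\mathcal F_0,\eta_0)<1.$$
For large $J$, their union contains every trace on $M_{k_J}(\mathcal C_J)$ that is stable through level $J$. Otherwise a diagonal limit would give a point of $\mathcal K$ outside the union.

Each realizable pair extends to a representation with such a trace. This contradicts the covering bound just proved. Hence $1\le h(M_\mu)<\infty$ for some $\mu\in\mathcal K$. ∎
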